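\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calO}{\mathcal O}
\newcommand{\calX}{\mathcal X}
\newcommand{\Xdeg}{\mathcal X^{\mathrm{deg}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rdim}{rel.dim}
\DeclareMathOperator{\vol}{vol}

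\begin{document}

\title[Degeneracy loci and intersection multiplicities]{Degeneracy loci and intersection multiplicities\\ in abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\calX$ be a $t$-nondegenerate subvariety of an abelian scheme over a number field. Barroero, Capuano, Ge and Tropeano showed that a dense open subset of $\calX$ avoids all flat group subschemes of relative dimension less than $t$. We extend this to the critical dimension: on a single dense open subset, all intersections with flat group subschemes of relative dimension $t$ have multiplicity one. We also treat positive-dimensional intersections. For subvarieties that are nondegenerate in the strongest sense, the result is a Bertini theorem: on a dense open subset, the intersection with every flat group subscheme is reduced and of the expected dimension, and the singular points of bounded height are not Zariski dense. The main tool is an arithmetic form of Sard's theorem for Galois orbits. We give applications to torsion loci and to the specialization of groups of sections.
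\end{abstract}

\maketitle

\section{Introduction}

The Zilber--Pink conjecture says that, away from a proper closed subset, a subvariety meets special subvarieties in the dimension that a parameter count predicts. It says nothing about the scheme structure of the intersections which do have that dimension. This paper studies that structure for group subschemes of abelian schemes.

Let $S$ be a normal quasi-projective variety, let $\pi:\calA\to S$ be an abelian scheme of relative dimension $g\ge1$, and let $\calX\subseteq\calA$ be a positive-dimensional irreducible closed subvariety, all defined over a number field $K\subseteq\CC$. An irreducible subvariety $Y\subseteq\calA$ determines a tautological point of the abelian variety $\calA_{\overline{\CC(Y)}}$. Let $B_Y$ be the smallest abelian subvariety containing this point up to translation by constant points and torsion points. The \emph{vertical defect} of $Y$ is
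\[
\delta_v(Y):=\dim B_Y-\dim Y .
\]
For $t\in\ZZ$, Gao's \emph{degeneracy locus} $\Xdeg(t)$ is the union of the positive-dimensional $Y\subseteq\calX$ with $\delta_v(Y)<t$. It is Zariski closed \cite{GaoBetti,Ge}, and $\calX$ is called \emph{$t$-nondegenerate} when $\Xdeg(t)\ne\calX$. Our starting point is the following result.

\begin{theorem}[{Barroero--Capuano--Ge--Tropeano \cite[Thm.~1.2]{BCGT}}]\label{thm:BCGT}
For $t>0$, only finitely many points of $\calX\setminus\Xdeg(t)$ lie in flat group subschemes of relative dimension less than $t$.
\end{theorem}

The set-theoretic side of the subject has moved quickly. OpenAI \cite{OAI1} gave a proof of the Zilber--Pink conjecture for abelian varieties. As reported in \cite[\S1]{DO}, Alp\"oge has since announced an effective proof for all mixed Shimura varieties, and OpenAI has released a proof \cite{OAI2}. These statements, like Theorem~\ref{thm:BCGT}, concern intersections of excessive dimension. In relative dimension exactly $t$ the intersection points can be Zariski dense, and Ge \cite{Ge} proved that they have bounded height outside $\Xdeg(t)$. We show that the \emph{multiple} ones are never dense.

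\begin{theorem}\label{thm:main}
Let $t\in\ZZ$ and suppose that $\calX$ is $t$-nondegenerate.
\begin{enumerate}
\item There is a dense open subset $U\subseteq\calX$ such that, for every flat group subscheme $\calH\subseteq\calA$, every irreducible component $Y$ of $U\cap\calH$ satisfies
\[
\rdim\calH-\dim Y\ge t,
\]
and has multiplicity one if equality holds.
\item For every $h_0>0$, there is a dense open subset $U_{h_0}\subseteq\calX$ such that
\[
\rdim\calH-\dim T_x(\calX\cap\calH)\ge t
\]
for every flat group subscheme $\calH$ and every $x\in(U_{h_0}\cap\calH)(\bar K)$ of height at most $h_0$.
\end{enumerate}
\end{theorem}

The inequality in (1) restates the nondensity given by Theorem~\ref{thm:BCGT}, and we quote it from there. The new assertions are the multiplicity statement and part (2). The multiplicity statement also holds over $\CC$; see Remark~\ref{rem:complex}.

The largest $t$ for which $\calX$ can be $t$-nondegenerate is $g-\dim\calX$, which may be negative. For this value we obtain a Bertini theorem in which no member of the family has to be general.

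\begin{cor}\label{cor:Bertini}
Suppose that $\calX$ is $(g-\dim\calX)$-nondegenerate. There is a dense open subset $U\subseteq\calX$ such that, for every flat group subscheme $\calH$, the scheme $U\cap\calH$ is reduced, and is either empty or of pure dimension $\dim\calX+\rdim\calH-g$. For every $h_0$, the points of height at most $h_0$ that are singular on one of these schemes are not Zariski dense in $\calX$.
\end{cor}

There is also a finiteness statement, but $\Xdeg(t)$ is too small to serve as its exceptional set. For example, let $E$ be an elliptic curve and let $C\to E$ be a finite map of smooth curves, ramified at a point $c$ above the origin. Take $S=C\times E$ and $\calA=E^2\times S$, and let $\calX$ be the graph of $C\times E\to E^2$. Then $\Xdeg(0)$ is empty, yet $(c,\zeta)$ is a multiple point of $\calX\cap\calA[N]$ for every $\zeta\in E[N]$.

To describe such loci, let $\nabla:T_x\calA\to\Lie\calA_{\pi(x)}$ be the projection along the Betti foliation, recalled in \S\ref{ss:Betti}. At a general point $z$ of a positive-dimensional irreducible $Z\subseteq\calX$, it sends $T_zZ$ into $\Lie B_Z$. We call $Z$ \emph{tangential} if, at every point $z$ of a dense open subset of $Z$, it also sends some vector of $T_z\calX\setminus T_zZ$ into $\Lie B_Z$. In the example, $\{c\}\times E$ is tangential. The variety $\calX$ itself never is.

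\begin{theorem}\label{thm:finite}
Let $t\in\ZZ$. There are a finite set $F\subseteq\calX(\bar K)$ and finitely many tangential subvarieties $Z_1,\dots,Z_m\subsetneq\calX$, with $\delta_v(Z_i)=t$, having the following property. Let $\calH$ be a flat group subscheme and let $Y$ be an irreducible component of $\calX\cap\calH$ not contained in
\[
\Xdeg(t)\cup Z_1\cup\dots\cup Z_m\cup F.
\]
Then $\rdim\calH-\dim Y\ge t$, and $Y$ has multiplicity one if equality holds.
\end{theorem}

The proof of Theorem~\ref{thm:finite} uses \cite{OAI2}, through Theorem~\ref{thm:Pink} below. No other result of this paper depends on \cite{OAI1} or \cite{OAI2}.

The earlier results on multiplicities that we know of concern curves.
\begin{itemize}
\item Corvaja--Demeio--Masser--Zannier \cite{CDMZ} and Ulmer--Urz\'ua \cite{UU} proved finiteness of the tangencies between a section of an elliptic surface and the torsion multisections. This corresponds to $g=\dim\calX=1$ in Corollary~\ref{cor:Bertini}.
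\item Ottolini \cite{Ott} treated tangencies between a curve in an abelian scheme over a curve and flat group subschemes. Theorem~\ref{thm:main} allows $\calX$ and $S$ of any dimension, but for curves it covers only the nondegenerate situation.
\item March\'e--Maurin \cite{MM} and Ballini--Capuano--Ottolini \cite{BCO} studied singular intersections in tori and in split semiabelian varieties.
\end{itemize}

Two natural questions remain open here. We cannot remove the height restriction from Theorem~\ref{thm:main}(2), which would replace ``reduced'' by ``smooth'' in Corollary~\ref{cor:Bertini}. Nor can we prove that corollary for every $\calX$ that generates $\calA$, although Proposition~\ref{prop:torsion} needs no nondegeneracy.

\subsection{The arithmetic input}
A flat group subscheme determines a projector in the real endomorphism algebra of $\calA$, and these projectors range over a compact set. This compactness underlies the bounded height theorems of Habegger \cite{Hab} and Ge \cite{Ge}. A sequence of intersection points therefore has a subsequence that is small for a limit projector $p$.

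Our main tool, Theorem~\ref{thm:Sard}, concerns generic sequences of bounded height that are small for $p$. It says that their Galois orbits put no mass, in the limit, on an analytic set whose image under the projected Betti map has less than full dimension. If $p$ is rational and this map is generically an immersion, that is a consequence of the equidistribution theorems of K\"uhne \cite{Kuhne} and Yuan--Zhang \cite{YZ}, which go back to \cite{SUZ}. For real combinations of sections of an elliptic surface, see DeMarco--Mavraki \cite{DM}. The use of a critical locus to contradict equidistribution comes from Zhang's proof of the Bogomolov conjecture \cite{Zhang}. In our setting the map may have positive-dimensional fibers. The relevant line bundle is then not big, and those theorems do not apply.

\subsection{Proof outline}
Let $r$ be the generic complex rank of the projected Betti map on $\calX$. We pull back a polarization by an endomorphism close to $Np$ and add a fixed ample bundle. The resulting arithmetic volume is at least a constant times $N^{2r}$. A compact piece of the critical locus, on the other hand, is covered by $O(N^{2r-1})$ tubes, on each of which the bundle has a frame of bounded norm. The box principle then yields a small section that is exponentially small along that piece. It follows that a point outside its divisor has large height if many of its conjugates are nearly critical.

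Tangency with a group subscheme is invariant under Galois conjugation, and mixed Ax--Schanuel bounds $r$ from below. This gives part (2). For part (1), we cut a multiple component by torsion conditions on an auxiliary elliptic curve, which produces points of bounded height on it. No counting of rational points is needed for the new assertions.

\subsection{Applications}
We first show that, for arbitrary $\calX$, the components of the torsion locus that have the expected dimension are of multiplicity one outside a proper closed subset. We then consider a finitely generated group of sections, under a variation hypothesis. We prove that all the schemes defined by the vanishing of its elements are reduced and of the expected codimension on one dense open subset of $S$. This contains the specialization result \cite[Prop.~7.5]{BCGT}.

Section~\ref{sec:schemes} contains the geometry and Section~\ref{sec:count} an estimate from complex analysis. The arithmetic results are in Section~\ref{sec:heights}. The theorems above are proved in Section~\ref{sec:proof}, and the applications in Section~\ref{sec:appl}.

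\subsection*{Notation and conventions}
\begin{enumerate}
\item Intersections are scheme-theoretic, and $T_x$ denotes the Zariski tangent space. An irreducible component is \emph{multiple} if the scheme is not reduced at its generic point.
\item Group subschemes are closed and may be defined over $\bar K\subseteq\CC$. We enlarge $K$ so that all endomorphisms of $\calA_{\bar K}/S_{\bar K}$ are defined over $K$.
\item We fix a symmetric, rigidified, relatively ample line bundle $L$ on $\calA$, with fiberwise N\'eron--Tate height $\hat h$. We also fix a projective immersion of $\calA$, and write $h\ge0$ for its Fubini--Study height. By the Silverman--Tate comparison, $\hat h\ll1+h$, and $h$ is bounded on a set exactly when the total height of \cite{BCGT} is.
\item A sequence of points or subvarieties of a variety $Z$ over $\bar K$ is \emph{generic} if each proper closed subset contains only finitely many of its terms. Since $\bar K$ is countable, every collection of subvarieties with dense union contains a generic sequence, possibly with repetitions.
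\item $\Delta_\rho^n\subseteq\CC^n$ is the open polydisc of radius $\rho$ about the origin.
\end{enumerate}

\section{Abelian schemes}\label{sec:schemes}

\subsection{Endomorphisms}
Put $\Gamma:=\End(\calA/S)$ and $\Gamma_\RR:=\Gamma\otimes\RR$, with the norm given by the Rosati involution of $L$. A \emph{projector} is a symmetric idempotent of $\Gamma_\RR$. The algebra $\Gamma_\RR$ acts on each $\Lie\calA_s$, and we write $\dim\ker p$ for the dimension of the kernel of $p$ there. It does not depend on $s$. The projectors form a compact set on which $\dim\ker p$ is locally constant.

A flat group subscheme $\calH$ is smooth and proper over $S$. Its identity component $\calH^0$ is the connected kernel of a unique projector $p_\calH\in\Gamma\otimes\QQ$, and $\calH$ is open and closed in $\ker(np_\calH)$ for a suitable $n\ge1$. Galois conjugates of $\calH$ have the same projector.

For $x\in\calA(\bar K)$, the function $\phi\mapsto\hat h(\phi x)$ extends to a positive semidefinite quadratic form on $\Gamma_\RR$. For each $\phi$ in a basis of $\Gamma$, a multiple of $L$ minus $\phi^*L$ is relatively ample. Hence
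\begin{equation}\label{eq:height}
\hat h(\phi x)\ll\|\phi\|^2\,\hat h(x),\qquad\text{and}\qquad \hat h(p_\calH x)=0\quad\text{for }x\in\calH(\bar K).
\end{equation}

\subsection{Betti coordinates and tangent spaces}\label{ss:Betti}
Locally on $\calA(\CC)$, choose a period matrix $\Pi$ of size $g\times2g$ and an abelian logarithm $z$, both holomorphic. The Betti coordinates $\beta\in\RR^{2g}$ are defined by $z=\Pi\beta$. An element $\phi\in\Gamma_\RR$ acts on $\beta$ by a constant real matrix, and on $z$ by a holomorphic matrix $M_\phi$ satisfying $M_\phi\Pi=\Pi\phi$. In particular, for fixed $b\in\RR^{2g}$,
\begin{equation}\label{eq:hol}
\Pi(\phi\beta-b)=M_\phi z-\Pi b\qquad\text{is holomorphic.}
\end{equation}
Define
\[
\nabla:=\Pi\,d\beta=dz-(d\Pi)\beta:\ T_x\calA\longrightarrow\Lie\calA_{\pi(x)} .
\]
This map is $\CC$-linear, independent of the choices, and real-analytic in $x$. It is the projection onto the vertical tangent space along the local section through $x$ on which $\beta$ is constant. If $x$ lies in a flat group subscheme $\calH$, then near $x$ the scheme $\calH$ is the translate of $\calH^0$ by this section. Therefore
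\begin{equation}\label{eq:tangent}
T_x(\calX\cap\calH)=\ker\bigl(p_\calH\nabla|_{T_x\calX}\bigr)\qquad(x\in\calX\cap\calH).
\end{equation}

For an irreducible subvariety $Z\subseteq\calA$ and a projector $p$, let $r_Z(p)$ be the maximum of $\rank(p\nabla|_{T_zZ})$ over the smooth complex points of $Z$. By analyticity, it is attained on a subset that is open and dense in the complex topology. The real rank of $d(p\beta)$ is twice the complex rank of $p\nabla$.

\subsection{Degeneracy loci and Ax--Schanuel}
Let $u:\CC^g\times\mathfrak H_g\to\mathfrak A_g$ uniformize the universal abelian variety with level-$3$ structure. We use Gao's mixed Ax--Schanuel theorem \cite{GaoAS} in the following form; see \cite[Prop.~3.2 and Rem.~3.4]{BCGT}. If $V$ is a connected complex submanifold of an open subset of $\CC^g\times\mathfrak H_g$, then
\begin{equation}\label{eq:AS}
\delta_v\bigl(u(V)^{\mathrm{Zar}}\bigr)\le\rdim V^{\mathrm{Zar}}-\dim V,
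\end{equation}
where the relative dimension is taken over $\mathfrak H_g$. The reference treats closed irreducible analytic sets, and we apply it to the smallest closed analytic set containing $V$.

The next lemma is of the same kind as the rank estimates in \cite{GaoBetti,Ge}. It holds for varieties over $\CC$.

\begin{lemma}\label{lem:rank}
Let $Z\subseteq\calX$ be irreducible and not contained in $\Xdeg(t)$. For every projector $p$,
\[
\dim Z-r_Z(p)\le\max\{0,\dim\ker p-t\}.
\]
\end{lemma}

\begin{proof}
Put $e:=\dim Z-r_Z(p)$ and suppose that $e>0$. Isogenies and \'etale base changes preserve ranks and vertical defects. We may therefore assume that there is a modular map $\iota:\calA\to\mathfrak A_g$.

Choose a smooth point of $Z\setminus\Xdeg(t)$ at which the rank is maximal, and let $b$ be its Betti vector. By \eqref{eq:hol}, the equation $p\beta=pb$ defines a complex submanifold of $Z$ of dimension $e$ near this point. Take a small connected open piece $F$ of it, disjoint from $\Xdeg(t)$, on which $\iota$ has constant rank $e'$. Let $V$ be the corresponding lift of $\iota(F)$, and put $Y:=F^{\mathrm{Zar}}$ and $Y':=\iota(F)^{\mathrm{Zar}}$.

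On $V$ we have $M_p(\tau)(z-\Pi(\tau)b)=0$, where $\Pi(\tau)=(\tau\ \ 1_g)$. The identity $M_p\Pi=\Pi p$ shows that $M_p(\tau)$ is affine-linear in $\tau$, so these equations are algebraic. The matrix $M_p(\tau)$ has rank $g-\dim\ker p$ on $V$. Thus $\rdim V^{\mathrm{Zar}}\le\dim\ker p$, and \eqref{eq:AS} gives $\delta_v(Y')\le\dim\ker p-e'$.

The fibers of $Y\to Y'$ have dimension at least $e-e'$ at the points of the Zariski dense subset $F$. Hence $\dim Y\ge\dim Y'+e-e'$. Since $\dim B_Y=\dim B_{Y'}$, we get $\delta_v(Y)\le\dim\ker p-e$. Finally, $Y$ is positive-dimensional and not contained in $\Xdeg(t)$, so $\delta_v(Y)\ge t$.
\end{proof}

\section{Counting holomorphic functions}\label{sec:count}

We need to count bounded holomorphic functions on a submanifold up to a given precision, with a leading constant that depends only on the volume. The use of Weierstrass polydiscs to obtain such uniformity follows Binyamini--Novikov \cite{BN}.

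\begin{lemma}\label{lem:entropy}
Let $1\le d<n$ and $v>0$. There is a constant $C=C(n,v)$ with the following property. Let $\Omega\subseteq\Delta_2^n$ be a closed complex submanifold of pure dimension $d$ and volume at most $v$. For all $\ell\ge\ell_0(\Omega)$, the holomorphic functions $F$ on $\Omega$ with $|F|\le1$ can be partitioned into at most $\exp(C\ell^{d+1})$ classes, in such a way that two functions in the same class differ by at most $e^{-\ell}$ on $\Omega\cap\overline{\Delta^n_1}$.
\end{lemma}

\begin{proof}
Consider polydiscs $P=P'\times P''\Subset\Delta_2^n$ in unitary affine coordinates, with $\dim P'=d$. Call $P$ \emph{adapted} to a set if the set does not meet $\overline{P'}\times\partial P''$. If $P$ is adapted to $\Omega$, then the projection $\varpi:\Omega\cap P\to P'$ is finite. Its degree is at most $v/\vol(P')$, and may be zero.

We claim that there is $C_1=C_1(n,v)$ such that $\overline{\Delta_1^n}$ is covered by at most $C_1$ sets $\frac12P'\times P''$, with $P$ adapted to $\Omega$ and of degree at most $C_1$. Otherwise, choose for each $j$ a submanifold $\Omega_j$ for which $C_1=j$ fails. By Bishop's theorem \cite[\S15]{Chirka}, a subsequence converges to an analytic set $\Omega_\infty$ that is empty or of pure dimension $d$. Every point of $\overline{\Delta_1^n}$ is the center of a polydisc adapted to $\Omega_\infty$, and finitely many of the corresponding sets $\frac12P'\times P''$ cover $\overline{\Delta_1^n}$. These polydiscs are adapted to all late terms of the subsequence, with bounded degrees. This is a contradiction.

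Now fix one adapted polydisc, of degree $\nu\le C_1$, and rescale $P'$ to $\Delta_1^d$. A finite map between manifolds of equal dimension is flat. Hence $\varpi_*\calO$ is locally free of rank $\nu$, and it is free because $P'$ is a polydisc. Choose a basis $e_1,\dots,e_\nu$ and write $F=\sum_i(F_i\circ\varpi)e_i$. By the open mapping theorem for Fr\'echet spaces, $|F|\le1$ implies $|F_i|\ll_\Omega1$ on $\overline{\Delta^d_{3/4}}$. The Taylor coefficients $a_{i,\alpha}$ of $F_i$ therefore satisfy
\[
2^{-|\alpha|}|a_{i,\alpha}|\ll_\Omega(2/3)^{|\alpha|}.
\]
On $\Delta^d_{1/2}$, the terms with $|\alpha|>5\ell$ contribute $O_\Omega(e^{-2\ell})$.

Classify $F$ by the numbers $2^{-|\alpha|}a_{i,\alpha}$ with $|\alpha|\le5\ell$, each recorded to precision $e^{-2\ell}$. There are at most $\nu(5\ell+1)^d$ such numbers, with $O_\Omega(e^{4\ell})$ possibilities for each. The $e_i$ are bounded above $\frac12P'$, so two functions in one class differ there by $O_\Omega(\ell^de^{-2\ell})$. For large $\ell$, the common refinement of these partitions over the polydiscs of the claim has the required properties.
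\end{proof}

\section{Heights and Galois orbits}\label{sec:heights}

In this section, $Z\subseteq\calA$ is a smooth, geometrically irreducible, locally closed subvariety over $K$, of dimension $d\ge1$. We fix a projector $p$ and put $r:=r_Z(p)$. For each $N\ge1$ we choose $\phi_N\in\Gamma$ with
\begin{equation}\label{eq:approx}
\|\phi_N-Np\|\ll1 .
\end{equation}
Implied constants do not depend on $N$.

\subsection{Adelic line bundles}
We use the theory of Yuan and Zhang \cite{YZ}, with additive notation. The geometric part of an adelic line bundle $\bar D$ is written $\tilde D$. A section is \emph{small} if its supremum norm is at most $1$ at every place. We need three facts.

\begin{enumerate}
\item[(a)] The bundle $L$ has a canonical nef adelic extension $\bar L$ with $[2]^*\bar L=4\bar L$. Its height function is $\hat h$. Its curvature is the Betti form, which is $v\mapsto\|\nabla v\|^2$ for a suitably normalized polarization metric. By uniqueness of the invariant extension, $\phi\mapsto\phi^*\bar L$ is quadratic on $\Gamma$. See \cite[\S\S6.1--6.2]{YZ}.
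\item[(b)] Intersection numbers of nef adelic line bundles are nonnegative. If $\bar D$ and $\bar D'$ are nef on $Z$, and $s(k)$ is the number of small sections of $k(\bar D-\bar D')$, then
\[
\lim_{k\to\infty}\frac{(d+1)!}{k^{d+1}}\log s(k)\ \ge\ \bar D^{d+1}-(d+1)\bar D^d\cdot\bar D'.
\]
See \cite[Thms.~5.2.1 and 5.2.2]{YZ}.
\item[(c)] If $\bar D$ is nef on $Z$, then $\tilde D^d\ge\int_{Z(\CC)}c_1(\bar D)^d$. See \cite[\S5.4]{YZ}.
\end{enumerate}

Let $\bar M$ be the nef adelic line bundle that defines $h$. Let $\bar{\mathbf 1}$ be the trivial bundle, with constant archimedean metrics chosen so that its height is $1$. We normalize intersection numbers so that $\bar D^d\cdot\bar{\mathbf 1}=\tilde D^d$. All bundles are restricted to $Z$.

Fix a compact neighborhood of a point of $Z(\CC)$ on which $p\nabla$ has rank $r$. There, \eqref{eq:approx} gives $\|\phi_N\nabla v\|=N\|p\nabla v\|+O(|v|)$. Integrating over this neighborhood and using (c), we find that for large $N$
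\begin{equation}\label{eq:volume}
(\phi_N^*\tilde L+\tilde M)^d\gg N^{2r},\qquad\text{and}\qquad(\phi_N^*\tilde L)^d\gg N^{2d}\quad\text{if }r=d.
\end{equation}

\subsection{Bounded height}
The following lemma is the argument of \cite{Hab,Ge}, localized at one projector.

\begin{lemma}\label{lem:bounded}
Suppose that $r=d$. Let $(x_n)$ be a generic sequence in $Z(\bar K)$, with $x_n\in\calH_n$ for flat group subschemes $\calH_n$ such that $p_{\calH_n}\to p$. Then $h(x_n)$ is bounded.
\end{lemma}

\begin{proof}
Put $\bar D:=\phi_N^*\bar L$. By (a), $\tilde D^{d-1}\cdot\tilde M\ll N^{2d-2}$. In view of \eqref{eq:volume}, for large $N$ there is an integer $a\gg N^2$ with $\tilde D^d>da\,\tilde D^{d-1}\cdot\tilde M$. Apply (b) to $\bar D+R\bar{\mathbf 1}$ and $a\bar M$. Its right-hand side is
\[
(d+1)R\bigl(\tilde D^d-da\,\tilde D^{d-1}\cdot\tilde M\bigr)
\]
plus a term independent of $R$, so it is positive for some $R=R(N)$. We obtain a nonzero small section. Outside its divisor, $a\,h(x)\le\hat h(\phi_Nx)+R$.

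For $n$ large in terms of $N$, \eqref{eq:height} gives
\[
\hat h(\phi_Nx_n)=\hat h\bigl((\phi_N-Np_{\calH_n})x_n\bigr)\le C(1+h(x_n)),
\]
with $C$ independent of $N$. It remains to fix $N$ so large that $a>C$.
\end{proof}

\subsection{Limits of Galois orbits}
For $x\in Z(\bar K)$, let $\mu_x$ be the uniform probability measure on the $\Gal(\bar K/K)$-orbit of $x$ in $Z(\CC)$.

\begin{theorem}\label{thm:Sard}
Let $(x_n)$ be a generic sequence in $Z(\bar K)$ with $h(x_n)$ bounded and $\hat h(px_n)\to0$. Then a subsequence of $(\mu_{x_n})$ converges weakly to a probability measure $\mu$ on $Z(\CC)$. Every such limit satisfies $\mu(W)=0$ in each of the following cases:
\begin{enumerate}
\item[(i)] $W=\{z\in Z(\CC):\rank(p\nabla|_{T_zZ})<r\}$;
\item[(ii)] $r=d$, and $W$ is a proper closed real-analytic subset of $Z(\CC)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The sequence eventually lies in an affine open subset of $Z$. Embed that subset as a closed subvariety of an affine space. The coordinates of $x_n$ have bounded height, so the proportion of conjugates of norm greater than $R$ is $O(1/\log R)$, uniformly in $n$. The measures are thus tight, which proves the first assertion. From now on assume that $\mu_{x_n}\to\mu$.

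If $r=0$, then $W$ is empty, so let $r\ge1$. Take a holomorphic chart $\Delta^d_3\subseteq Z(\CC)$ on which $\Pi$ and $\beta$ are defined. It suffices to prove that $\mu(W_0)=0$ for $W_0:=W\cap\overline{\Delta_1^d}$.

\emph{Step 1: a covering by tubes.} The compact subanalytic set $p\beta(W_0)$ has real dimension at most $2r-1$. In case (ii) this holds because $\dim_\RR W_0<2d$. In case (i) it holds because $p\beta$ has rank at most $2r-2$ on each stratum of $W_0$. Such a set is covered by $O(N^{2r-1})$ balls of radius $1/N$; see \cite[Ch.~5]{YC}. By \eqref{eq:approx}, the set $\phi_N\beta(W_0)$ is then covered by $O(N^{2r-1})$ balls of any fixed radius.

For $b\in\RR^{2g}$, put
\[
u_b:=\Pi(\phi_N\beta-b),\qquad \Omega_b:=\{\zeta\in\Delta_2^d:u_b(\zeta)\in\Delta_2^g\},\qquad \Omega_b':=\{\zeta\in\overline{\Delta_1^d}:u_b(\zeta)\in\overline{\Delta_1^g}\}.
\]
We have shown that $O(N^{2r-1})$ of the sets $\Omega'_b$ cover $W_0$.

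By \eqref{eq:hol}, the graph of $u_b$ identifies $\Omega_b$ with a closed complex submanifold of $\Delta_2^{d+g}$. These submanifolds belong to a single family definable in $\RR_{\mathrm{an}}$, with parameters in $\Gamma_\RR\times\RR^{2g}$. The finite fibers of their coordinate projections to $\CC^d$ therefore have uniformly bounded cardinality. By Wirtinger's formula, their volumes are bounded independently of $N$ and $b$. So Lemma~\ref{lem:entropy} applies to all of them with one constant $C$.

\emph{Step 2: frames.} Put $\bar D_N:=\phi_N^*\bar L+\bar M+\bar{\mathbf 1}$. Choose $b'\in[0,1]^{2g}$ with $b'\equiv b\pmod{\ZZ^{2g}}$. On $\Omega_b$, the morphism $\phi_N$ lifts through the fiberwise exponential to
\[
\zeta\longmapsto\bigl(\zeta,\ u_b(\zeta)+\Pi(\zeta)b'\bigr)\in\Delta_3^d\times\CC^g.
\]
This map takes values in a compact set independent of $N$ and $b$. The pullback of $L$ to $\Delta_3^d\times\CC^g$ is trivial, and so is $M$ on $\Delta_3^d$. Fixing frames for these two bundles, we obtain on each $\Omega_b$ a holomorphic frame of $D_N$ whose norm lies in $[e^{-C_2},e^{C_2}]$. The constant $C_2$ is independent of $N$ and $b$.

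\emph{Step 3: an auxiliary section.} Fix $A>0$. In the frame of Step 2, a small section of $k\bar D_N$ is a holomorphic function on $\Omega_b$ bounded by $e^{C_2k}$. Rescale, and apply Lemma~\ref{lem:entropy} with $\ell=(A+2C_2)k$ on each tube of the covering. For $k$ large in terms of $N$, the small sections fall into at most
\[
\exp\bigl(C_3N^{2r-1}(A+2C_2)^{d+1}k^{d+1}\bigr)
\]
classes, such that the difference of two sections in one class has norm at most $e^{-Ak}$ on $W_0$.

On the other hand, $\bar D_N^{d+1}\ge\bar D_N^d\cdot\bar{\mathbf 1}\gg N^{2r}$ by \eqref{eq:volume}. By (b), there are at least $\exp(cN^{2r}k^{d+1})$ small sections when $k$ is large. The constants $C_3$ and $c>0$ do not depend on $N$. Choose first $N$ and then $k$ large enough. Two distinct small sections lie in the same class, and we let $s$ be their difference. Its norm is at most $1$ at the finite places and at most $2$ at the infinite places. Moreover, $\|s\|<2e^{-Ak}$ on an open neighborhood $V$ of $W_0$.

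\emph{Step 4: conclusion.} For large $n$, no conjugate of $x_n$ lies on the divisor of $s$. Computing the height with $s$ gives
\[
\frac{A}{[K:\QQ]}\,\mu_{x_n}(V)-\log2\ \le\ h_{\bar D_N}(x_n)=\hat h(\phi_Nx_n)+h(x_n)+1 .
\]
By \eqref{eq:height} and \eqref{eq:approx}, we have $\hat h(\phi_Nx_n)\le2N^2\hat h(px_n)+O(\hat h(x_n))$. Hence $\limsup_nh_{\bar D_N}(x_n)\le C_4$, with $C_4$ independent of $A$ and $N$. Therefore
\[
\mu(W_0)\le\mu(V)\le\liminf_{n}\mu_{x_n}(V)\le\frac{[K:\QQ](C_4+\log2)}{A}.
\]
Letting $A\to\infty$ completes the proof.
\end{proof}

\section{Multiplicities and nondegeneracy}\label{sec:proof}

\subsection{Reductions}
Let $Z\subseteq\calX$ be an irreducible subvariety over $\bar K$ of dimension $d\ge1$. When studying generic sequences in $Z$, we may enlarge $K$ and replace $Z$ by a dense open subset. We thus assume that $Z$ is smooth, affine and defined over $K$, and that the spaces $T_z\calX$ form a vector bundle over $Z$. For a projector $p$ and an integer $e\ge0$, the set
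\[
W(p,e):=\bigl\{z\in Z(\CC):\dim\ker(p\nabla|_{T_z\calX})>e\bigr\}
\]
is then closed and real-analytic. We make two observations.

\begin{enumerate}
\item[(A)] Suppose that $x_n\in(Z\cap\calH_n)(\bar K)$, that $\dim T_{x_n}(\calX\cap\calH_n)>e$, and that $p_{\calH_n}\to p$. Then every limit in $Z(\CC)$ of conjugates of $x_n$, as $n\to\infty$, lies in $W(p,e)$. Indeed, conjugation preserves both the dimension of the tangent space and the projector. By \eqref{eq:tangent}, all conjugates of $x_n$ lie in $W(p_{\calH_n},e)$. The dimension of the kernel is upper semicontinuous in $(z,p)$.
\item[(B)] If $Y$ is a multiple component of $\calX\cap\calH$, then $\dim T_y(\calX\cap\calH)>\dim Y$ at every closed point $y\in Y$. Otherwise $\calX\cap\calH$ would be regular at $y$, and so reduced at the generic point of $Y$.
\end{enumerate}

\subsection{Cutting down to points}
In this subsection, $(Y_n)$ is a generic sequence of irreducible subvarieties of $Z$ of dimension $e$, and $\calH_n\supseteq Y_n$ are flat group subschemes. We assume that
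\begin{equation}\label{eq:hyp}
p_{\calH_n}\to p\qquad\text{and}\qquad r_Z(p)\ge d-e .
\end{equation}
Let $E$ be any elliptic curve over $\bar K$. Give the abelian scheme $\calA\times E^e$ a product polarization, and put $p':=p\oplus1$.

\begin{lemma}\label{lem:slice}
After shrinking $Z$ and passing to a subsequence, there is an irreducible locally closed subvariety $Z'\subseteq Z\times E^e$ such that:
\begin{enumerate}
\item $Z'\to Z$ is \'etale, $Z'\to E^e$ is dominant, and $r_{Z'}(p')=d$;
\item $Z'$ contains a generic sequence $x_n'=(x_n,\zeta_n)$ of bounded height, with $x_n\in Y_n$ and $\zeta_n$ torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
Shrink $Z$ so that there is an \'etale map $(f_1,\dots,f_d):Z\to\mathbb A^d$. Choose $z_0\in Z(\CC)$ at which the kernel of $p\nabla|_{T_{z_0}Z}$ has dimension at most $e$. After a general linear change of coordinates, any $e$ of the forms $df_i$ are jointly injective on this kernel. For each $n$, some $e$ of the $f_i$ are algebraically independent on $Y_n$. Passing to a subsequence and renumbering, we may assume that these are $f_1,\dots,f_e$.

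Let $\xi:E\setminus E[2]\to\mathbb A^1$ be the first Weierstrass coordinate. The scheme
\[
\tilde Z:=\bigl\{(z,\zeta)\in Z\times(E\setminus E[2])^e:\ f_i(z)=\xi(\zeta^{(i)})\text{ for }1\le i\le e\bigr\}
\]
is \'etale over $Z$ and smooth over $E^e$. The points of $Y_n$ that lift to a point of $\tilde Z$ with $\zeta$ torsion are Zariski dense in $Y_n$. Enumerating the proper closed subsets of $Z$, we can choose such lifts $(x_n,\zeta_n)$ with $(x_n)$ generic in $Z$. A subsequence lies in one component $Z'$ of $\tilde Z$, and is generic there.

The kernel of $p'\nabla$ on $T_{(z,\zeta)}Z'=T_zZ$ is the common kernel of $p\nabla,df_1,\dots,df_e$. This common kernel vanishes at $z_0$, and hence on a dense subset of $Z(\CC)$. So $r_{Z'}(p')=d$. Finally, $x_n'$ lies in a flat group subscheme $\calH_n\times E^e[N_n]$, whose projector tends to $p'$. Lemma~\ref{lem:bounded} shows that its height is bounded.
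\end{proof}

\begin{prop}\label{prop:limit}
Assume \eqref{eq:hyp}, and suppose that each $Y_n$ is open in a multiple component of $\calX\cap\calH_n$. Then $W(p,e)=Z(\CC)$.
\end{prop}

\begin{proof}
Take $Z'$ and $(x_n')$ from Lemma~\ref{lem:slice}, enlarging $K$ as needed. Since the heights are bounded, \eqref{eq:height} gives $\hat h(p'x_n')\to0$. Let $\mu$ be a limit measure on $Z'(\CC)$, as in Theorem~\ref{thm:Sard}. By (A) and (B), it is supported on the preimage of $W(p,e)$. By case (ii) of that theorem, this preimage is all of $Z'(\CC)$. The real-analytic set $W(p,e)$ thus has an interior point, and $Z(\CC)$ is connected.
\end{proof}

Taking for $Z$ a dense open subset of $\calX$, we obtain the following.

\begin{cor}\label{cor:rank}
Let $(Y_n)$ be a generic sequence in $\calX$, where $Y_n$ is a multiple component of $\calX\cap\calH_n$ of codimension $c$ in $\calX$. If $p_{\calH_n}\to p$, then $r_\calX(p)<c$.
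\end{cor}

\begin{proof}
Otherwise \eqref{eq:hyp} holds with $e=\dim\calX-c$. A point of maximal rank then lies outside $W(p,e)$, contrary to Proposition~\ref{prop:limit}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
(1) Let $Y$ be a component of $\calX\cap\calH$ with $\rdim\calH-\dim Y<t$. If $\dim Y>0$, then $Y\subseteq\Xdeg(t)$, because $\dim B_Y\le\rdim\calH$. If $Y$ is a point outside $\Xdeg(t)$, then it belongs to the finite set of Theorem~\ref{thm:BCGT}. So these components are not dense in $\calX$.

Suppose that the multiple components with $\rdim\calH-\dim Y=t$ are dense. Extract a generic sequence of them such that $\dim Y_n=e$ is constant and $p_{\calH_n}$ converges to a projector $p$. Then $\dim\ker p=e+t$, and Lemma~\ref{lem:rank} gives $r_\calX(p)\ge\dim\calX-e$. This contradicts Corollary~\ref{cor:rank}.

(2) Suppose that the assertion fails. Then there is a generic sequence $(x_n)$ in $\calX$, of height at most $h_0$, with $x_n\in\calH_n$ and
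\[
\dim T_{x_n}(\calX\cap\calH_n)>\rdim\calH_n-t.
\]
We may assume that $\rdim\calH_n$ is constant and that $p_{\calH_n}\to p$. By Theorem~\ref{thm:BCGT}, we have $\rdim\calH_n\ge t$. Put $e:=\dim\calX-r_\calX(p)$. Lemma~\ref{lem:rank} gives $e\le\rdim\calH_n-t$.

Take for $Z$ a smooth affine dense open subset of $\calX$. By \eqref{eq:height}, $\hat h(px_n)\to0$, so Theorem~\ref{thm:Sard} provides a limit probability measure $\mu$. By (A), it is supported on $W(p,e)$. This is the set in case (i) of that theorem, which has measure zero. We have reached a contradiction. \qed

\begin{proof}[Proof of Corollary~\ref{cor:Bertini}]
Apply Theorem~\ref{thm:main} with $t=g-\dim\calX$, and take $U$ smooth. As $\calH$ is smooth over $S$, it is locally defined in $\calA$ by $g-\rdim\calH$ equations. Every component $Y$ of $U\cap\calH$ therefore has $\rdim\calH-\dim Y\le t$. By part (1), equality holds and $Y$ has multiplicity one. Thus $U\cap\calH$ is a generically reduced local complete intersection, and so it is reduced. The last assertion follows from part (2).
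\end{proof}

\begin{remark}\label{rem:complex}
Suppose that $S$, $\calA$ and $\calX$ are only defined over $\CC$, and that $\calX$ is $t$-nondegenerate. The multiple components with $\rdim\calH-\dim Y=t$ are still not dense. To see this, spread out the data and the ring $\Gamma$ over a $\bar\QQ$-variety whose function field is a field of definition. We get $\tilde\calX\subseteq\tilde\calA$ over a number field, with $\calX$ as a geometric generic fiber. We may assume that each $\calH$ is the kernel of an element of $\Gamma$. Each multiple component $Y$ then spreads out to a multiple component of the same codimension in $\tilde\calX$. If the $Y$ were dense, we could extract a generic sequence in $\tilde\calX$ of constant codimension $c$, with a limit projector $p$. Lemma~\ref{lem:rank} would give $r_{\tilde\calX}(p)\ge r_\calX(p)\ge c$, contrary to Corollary~\ref{cor:rank}.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:finite}}
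We use the following case of \cite[Conj.~6.1]{Pink}. Pink showed in \cite[\S6]{Pink} that it follows from the Zilber--Pink conjecture for mixed Shimura varieties, for which we refer to \cite{OAI2}.

\begin{theorem}\label{thm:Pink}
Let $\calG\to T$ be an abelian scheme over a smooth variety over $\bar\QQ$. Let $P$ be a section whose multiples are Zariski dense in the geometric generic fiber. The points $s\in T(\bar\QQ)$ for which $P(s)$ lies in an algebraic subgroup of $\calG_s$ of codimension greater than $\dim T$ are not Zariski dense in $T$.
\end{theorem}

As in the proof of Theorem~\ref{thm:main}, the components with $\rdim\calH-\dim Y<t$ lie in the union of $\Xdeg(t)$ and a finite set. Consider the multiple components $Y\not\subseteq\Xdeg(t)$ with $\rdim\calH-\dim Y=t$. Let $Z$ be an irreducible component of the Zariski closure of their union, of dimension $d\ge1$. It suffices to show that $\delta_v(Z)=t$ and that $Z$ is tangential.

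Since $Z\not\subseteq\Xdeg(t)$, we have $\delta_v(Z)\ge t$. Choose a generic sequence $(Y_n)$ of the above components in $Z$, with $\dim Y_n=e$, $\rdim\calH_n=e+t$ and $p_{\calH_n}\to p$. By Lemma~\ref{lem:rank}, condition \eqref{eq:hyp} holds.

Shrink $Z$ as before. A suitable multiple $mP$ of the tautological section of $\calA\times_SZ\to Z$ generates an abelian subscheme $\calG$. Its geometric generic fiber contains $B_Z$. Choose an elliptic curve $E$ that is not isogenous to a factor of this fiber, and apply Lemma~\ref{lem:slice}.

Over $Z'$, consider the section $(z,\zeta)\mapsto(mz,\zeta)$ of $\calG\times E^e$. The algebraic group generated by its generic value surjects onto both factors. They have no isogeny factor in common, so this group is the whole product. At $x_n'$, a multiple of the section lies in $(\calH_{n,\pi(x_n)}\cap\calG_{x_n})\times\{0\}$. As $(x_n')$ is generic, Theorem~\ref{thm:Pink} shows that for large $n$
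\[
d\ \ge\ \rdim\calG+e-\dim\bigl(\calH_{n,\pi(x_n)}\cap\calG_{x_n}\bigr)\ \ge\ \rdim\calG-t\ \ge\ \dim B_Z-t\ \ge\ d .
\]
Equality holds throughout. Hence $\delta_v(Z)=t$, the geometric generic fiber of $\calG$ is $B_Z$, and $\calH_n^0$ is contained in $\calG$ above $x_n$. An inclusion between abelian subschemes that holds in one fiber holds in every fiber over the connected base $Z$. Passing to the limit, we get $\ker p\subseteq\Lie\calG$.

By Proposition~\ref{prop:limit}, the kernel of $p\nabla$ on $T_z\calX$ has dimension greater than $e$ for every $z\in Z(\CC)$. By \eqref{eq:hyp}, its kernel on $T_zZ$ has dimension at most $e$ for $z$ in a dense subset. For such $z$, the map
\[
T_z\calX/T_zZ\longrightarrow\Lie\calA_{\pi(z)}/\Lie\calG_z
\]
induced by $\nabla$ is not injective. Noninjectivity is a closed condition, so it holds on all of $Z(\CC)$. Thus $Z$ is tangential. \qed

\section{Applications}\label{sec:appl}

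\subsection{Torsion loci}
When the identity component of $\calH$ is fixed, no hypothesis on $\calX$ is needed. The case $\calB=0$ below concerns the schemes $\calX\cap\calA[N]$.

\begin{prop}\label{prop:torsion}
Let $\calB\subseteq\calA$ be an abelian subscheme of relative codimension $c$. There is a dense open subset $U\subseteq\calX$ such that, for every $N\ge1$, every component of $U\cap[N]^{-1}\calB$ of codimension $c$ in $U$ has multiplicity one.
\end{prop}

\begin{proof}
We may assume that $c>0$. All the group schemes $[N]^{-1}\calB$ have the projector $p:=p_\calB$. By Corollary~\ref{cor:rank}, it suffices to show that $r_\calX(p)\ge c$ as soon as one component $Y$ of codimension $c$ meets the smooth locus of $\calX$.

Through a general point $y\in Y$, choose a $c$-dimensional complex submanifold $D\subseteq\calX(\CC)$ that meets $[N]^{-1}\calB$ only at $y$. On $D$, the function $\Pi p(\beta-\beta(y))$ is a holomorphic section of the rank-$c$ bundle $p\Lie\calA$, with an isolated zero at $y$. Its local degree is therefore positive. It differs from the real map $p(\beta-\beta(y)):D\to p\RR^{2g}$ by a continuous family of linear isomorphisms. That map thus has nonzero local degree, and its image has an interior point. By Sard's theorem it has rank $2c$ somewhere, so $r_\calX(p)\ge c$.
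\end{proof}

\subsection{Specialization of section groups}
Let $S$ be smooth of dimension $d\ge1$. An abelian variety over $\overline{K(S)}$ has \emph{maximal variation} if its moduli map is generically finite.

\begin{prop}\label{prop:sections}
Suppose that every simple factor of the geometric generic fiber $A$ of $\calA/S$ has maximal variation. Let $\Lambda\subseteq\calA(S)$ be a finitely generated subgroup. There is a dense open subset $U\subseteq S$ such that, for all $l\ge1$ and all $Q_1,\dots,Q_l\in\Lambda$, the closed subscheme
\[
\{Q_1=\dots=Q_l=0\}\subseteq U
\]
is reduced. If it is nonempty, it has pure codimension equal to the dimension of the algebraic subgroup of $A^l$ generated by $(Q_1,\dots,Q_l)$.
\end{prop}

If the simple factors have dimension greater than $d$, it follows that specialization of $\Lambda$ is injective on $U$. This is \cite[Prop.~7.5]{BCGT}.

\begin{proof}
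We may pass to a finite \'etale cover of $S$, and so assume that $\calA$ has a level-$3$ structure. Let $P_1,\dots,P_n$ generate $\Lambda$. For a suitable $m\ge1$, the section $R:=m(P_1,\dots,P_n)$ generates an abelian subscheme $\calG\subseteq\calA^n$. We may assume that $\calG\ne0$. Put $t:=\rdim\calG-d$.

We check that $R(S)\subseteq\calG$ is $t$-nondegenerate. By Gao's criterion \cite[Thm.~3.7]{BCGT}, it would otherwise admit an abelian subscheme $\calB\subseteq\calG$ such that the image of $R(S)$ in the universal family for $\calG/\calB$ has dimension less than $d-\max\{0,\rdim\calB-t\}$. If $\calB\ne\calG$, the image has dimension $d$, by maximal variation. If $\calB=\calG$, the bound is $0$. Both cases are impossible.

Let $U\subseteq S\cong R(S)$ be given by Corollary~\ref{cor:Bertini}. For $Q=(Q_1,\dots,Q_l)$, there is a homomorphism $\psi:\calG\to\calA^l$ with $mQ=\psi\circ R$. Its image is generated by $mQ$. Its kernel is flat, of relative codimension equal to the dimension of the group generated by $Q$. Hence $\{mQ=0\}\cap U$ is reduced and has the stated codimension. Since $\calA[m]$ is \'etale over $S$, the scheme $\{Q=0\}$ is open and closed in $\{mQ=0\}$.
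\end{proof}

\begin{thebibliography}{99}

\bibitem{BCO} F.~Ballini, L.~Capuano and N.~Ottolini, \emph{Singular intersections in split semiabelian varieties}, arXiv:2609.35307.

\bibitem{BCGT} F.~Barroero, L.~Capuano, T.~Ge and F.~Tropeano, \emph{Degeneracy loci and unlikely intersections in abelian schemes}, arXiv:2610.06518.

\bibitem{BN} G.~Binyamini and D.~Novikov, \emph{The Pila--Wilkie theorem for subanalytic families: a complex analytic approach}, Compos. Math. \textbf{153} (2017).

\bibitem{Chirka} E.~M.~Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

\bibitem{CDMZ} P.~Corvaja, J.~Demeio, D.~Masser and U.~Zannier, \emph{On the torsion values for sections of an elliptic scheme}, J. Reine Angew. Math. \textbf{782} (2022).

\bibitem{DM} L.~DeMarco and N.~M.~Mavraki, \emph{Elliptic surfaces and intersections of adelic $\RR$-divisors}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem{DO} G.~A.~Dill and N.~Ottolini, \emph{On the Zilber--Pink conjecture for complex semiabelian varieties}, arXiv:2612.22379.

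\bibitem{GaoBetti} Z.~Gao, \emph{Generic rank of Betti map and unlikely intersections}, Compos. Math. \textbf{156} (2020).

\bibitem{GaoAS} Z.~Gao, \emph{Mixed Ax--Schanuel for the universal abelian varieties and some applications}, Compos. Math. \textbf{156} (2020).

\bibitem{Ge} T.~Ge, \emph{Intersecting subvarieties of abelian schemes with group subschemes I}, arXiv:2411.16108.

\bibitem{Hab} P.~Habegger, \emph{Intersecting subvarieties of abelian varieties with algebraic subgroups of complementary dimension}, Invent. Math. \textbf{176} (2009).

\bibitem{Kuhne} L.~K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem{MM} J.~March\'e and G.~Maurin, \emph{Singular intersections of subgroups and character varieties}, Math. Ann. \textbf{386} (2023).

\bibitem{OAI1} OpenAI, \emph{The abelian Zilber--Pink conjecture}, preprint, September 2026, github.com/openai/math.

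\bibitem{OAI2} OpenAI, proof of the Zilber--Pink conjecture for mixed Shimura varieties, with a Lean formalization, 2026; cited here as reported in \cite[\S1]{DO}.

\bibitem{Ott} N.~Ottolini, \emph{Singular intersections in families of abelian varieties}, arXiv:2506.15344.

\bibitem{Pink} R.~Pink, \emph{A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang}, preprint, 2005.

\bibitem{SUZ} L.~Szpiro, E.~Ullmo and S.~Zhang, \emph{\'Equir\'epartition des petits points}, Invent. Math. \textbf{127} (1997).

\bibitem{UU} D.~Ulmer and G.~Urz\'ua, \emph{Transversality of sections on elliptic surfaces with applications to elliptic divisibility sequences and geometric surfaces}, Selecta Math. \textbf{28} (2022).

\bibitem{YC} Y.~Yomdin and G.~Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\bibitem{YZ} X.~Yuan and S.~Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

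\bibitem{Zhang} S.~Zhang, \emph{Equidistribution of small points on abelian varieties}, Ann. of Math. \textbf{147} (1998).

\end{thebibliography}

\end{document}
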